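\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{cons}[defn]{Construction}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Of}{\mathcal{O}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsu}{\mathfrak{su}}
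\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\re}{Re}

\title{$\mathrm{Spin}(7)$ Moduli Problems and Virtual Cycles\\ on Calabi--Yau Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
On a projective Calabi--Yau fourfold, we prove that the virtual classes defined by the $\mathrm{Spin}(7)$-instanton equation and by the Cayley equation agree with the Oh--Thomas virtual cycles of stable bundles and of smooth surfaces. The moduli spaces may be singular, nonreduced and noncompact. Their Kuranishi models are isotopic to the derived manifolds of Borisov and Joyce, which gives an equality of classes over the integers. We also identify the reduced virtual cycles of Bae, Kool and Park on these spaces with virtual counts of instantons and Cayley submanifolds in a real family of Calabi--Yau structures. The proofs rest on a uniqueness theorem: a symmetric obstruction theory has exactly one real form up to isotopy, and being a real form is a local condition.
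\end{abstract}

\tableofcontents

\section{Introduction}

A Calabi--Yau fourfold is both an algebraic variety and a $\mathrm{Spin}(7)$-manifold, and each structure comes with its own enumerative theory. This paper compares the two. We have two aims.
\begin{enumerate}[$(1)$]
\item Prove that the virtual count of $\mathrm{Spin}(7)$-instantons proposed by Donaldson and Thomas \cite{DT}, and the analogous count of Cayley submanifolds, are given by the virtual cycles that Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT1} construct from derived algebraic geometry.
\item Find the elliptic problem whose virtual class is the \emph{reduced} cycle of Bae--Kool--Park \cite{BKP}. This is the relevant cycle when the second Chern character does not remain a Hodge class under first order deformations of the fourfold, as is usual for surfaces.
\end{enumerate}

Let $X$ be a smooth connected projective fourfold with a nowhere vanishing holomorphic $4$-form $\Omega$ and a Ricci-flat K\"ahler form $\omega$ in an ample class. We normalize by $\Omega\wedge\bar\Omega=16\,\omega^4/4!$, so that
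\[ \Phi=\tfrac12\omega^2+\re\Omega \]
is a $\mathrm{Spin}(7)$-structure. We consider two pairs $(M,\cM)$, consisting of a nonempty quasi-projective moduli scheme $M$ and the solution space $\cM$ of an elliptic equation.
\begin{enumerate}
\item[$(B)$] \emph{Bundles.} Fix a Hermitian vector bundle $\mathsf H$ on $X$ and a holomorphic structure on $\det\mathsf H$. The scheme $M$ parametrizes slope stable holomorphic structures on $\mathsf H$ with this determinant. The space $\cM$ consists of the gauge equivalence classes of irreducible unitary connections that induce the Chern connection on $\det\mathsf H$ and whose trace-free curvature has no component in $\Lambda^2_7$.
\item[$(S)$] \emph{Surfaces.} The scheme $M$ is the open subscheme of the Hilbert scheme parametrizing smooth connected surfaces $S\subset X$ with fixed $\mathrm{ch}(\Of_S)$. The space $\cM$ consists of the compact connected embedded Cayley submanifolds of $(X,\Phi)$, with the $C^\infty$ topology.
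\end{enumerate}
In both cases $M$ is a moduli space of stable sheaves with fixed determinant, so it has a three-term symmetric obstruction theory $\EE$. Let $\vd$ be its rank. The obstruction space $\Ob_m$ at a point $m$ is $H^2(X,\fsl(\mathsf H))$, for the holomorphic structure $m$, or $H^1(S,N_S)$. We scale the Serre duality form on $\Ob_m$ so that on Dolbeault representatives it is
\begin{equation}\label{eq:q}
q(\alpha)=-\int_X\tr(\alpha\wedge\alpha)\wedge\Omega\quad\text{in case }(B),\qquad q(\alpha)=-\int_S(\id+\alpha)^*\Omega\quad\text{in case }(S).
\end{equation}
In the second formula $\alpha$ is read as an antilinear map $TS\to N_S\subset TX$. An orientation of $\EE$ determines the Oh--Thomas cycle $[M]^{\vir}\in A_{\vd/2}(M;\Z[\frac12])$, which is zero by convention if $\vd$ is odd. On the other side, finite dimensional reduction of the elliptic equation gives a Kuranishi model, and an orientation of this model gives a class $[\cM]^{\vir}$ in Borel--Moore homology. We write $|M|$ for the set of closed points of $M$ with the analytic topology.

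\begin{thm}[Comparison of virtual classes]\label{thm:main}
In cases $(B)$ and $(S)$, the space $|M|$ is naturally an open and closed subset of $\cM$, and it is all of $\cM$ in case $(B)$. On this subset the following hold.
\begin{enumerate}[$(1)$]
\item Orientations of $\cM$ correspond bijectively to orientations of $\EE$. For corresponding orientations,
\[ [\cM]^{\vir}=\cl\,[M]^{\vir}\quad\text{in }H^{\BM}_{\vd}\big(|M|;\Z[\tfrac12]\big). \]
\item The Kuranishi model of $\cM$ is isotopic to every Borisov--Joyce derived manifold attached to a $(-2)$-shifted symplectic derived scheme that induces $\EE$. In particular, $[\cM]^{\vir}$ equals the Borisov--Joyce class with integer coefficients.
\end{enumerate}
\end{thm}

An isotopy is a derived bordism with underlying space $|M|\times[0,1]$, of the kind specified in Definition \ref{defn:isotopy}. Part $(2)$ applies to the derived moduli scheme of sheaves with its shifted symplectic form \cite{PTVV,STV}.

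For the second result we let the Calabi--Yau structure vary. In case $(B)$ assume that the determinant is trivial, as in \cite{BKP}. A $\dbar$-closed Beltrami form $\mu\in\Omega^{0,1}(T_X)$ determines a class
\begin{equation}\label{eq:o}
o_m(\mu)=[\mu\lrcorner F]\quad\text{in case }(B),\qquad o_m(\mu)=[\mu|_S\bmod TS]\quad\text{in case }(S)
\end{equation}
in $\Ob_m$, where $F$ is the curvature of a Chern connection. The quadratic form $q\circ o_m$ on $H^1(X,T_X)$ is independent of $m$. Its rank $\ell$ is the codimension of the Zariski tangent space to the Hodge locus of $\mathrm{ch}_2$. Bae, Kool and Park remove a trivial summand of rank $\ell$ from $\EE$ to obtain a complex $\EE^{\red}$ and a cycle $[M]^{\red}$ of dimension $(\vd+\ell)/2$.

A \emph{positive slice} is a smooth family $(J_b,\omega_b,\Omega_b)$ of Calabi--Yau structures over a ball $\Delta\subset\R^\ell$, equal to the given structure at $b=0$, such that the Kodaira--Spencer map pulls $q\circ o_m$ back to a real positive definite form on $T_0\Delta$. Positive slices exist by the Bogomolov--Tian--Todorov theorem and Yau's theorem. Let $\cM_\Delta$ be the space of pairs of a point $b\in\Delta$ and an instanton or Cayley submanifold for $\Phi_b$.

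\begin{thm}[Reduced cycles as family counts]\label{thm:reduced}
For a positive slice $\Delta$, the subset $|M|\times\{0\}$ is open and closed in $\cM_\Delta$. On this subset, orientations of $\cM_\Delta$ correspond bijectively to orientations of $\EE^{\red}$, and
\[ [\cM_\Delta]^{\vir}=\cl\,[M]^{\red}\quad\text{in }H^{\BM}_{\vd+\ell}\big(|M|;\Z[\tfrac12]\big). \]
\end{thm}

\begin{ex}
For planes in a smooth sextic fourfold, $\vd=-19$ and $\ell=19$, and each plane contributes $\pm1$ to the reduced cycle \cite[Examples 1.5 and 1.8]{BKP}. The Hodge locus has real codimension $38$. By Theorem \ref{thm:reduced}, the reduced cycle counts these planes as Cayley submanifolds in a family with $19$ real parameters.
\end{ex}

\begin{rmk}[Relation to other work]
That the instantons in case $(B)$ are Hermitian Yang--Mills is due to Lewis \cite{Lewis}. Cao and Leung \cite{CL1} showed that a Kuranishi map of $\cM$ is the self-dual part of a Kuranishi map of $M$. They defined the gauge theoretic class when the Gieseker moduli space consists of slope stable bundles. They also observed that their local models satisfy a weak Darboux condition which suffices for the gluing in \cite{BJ}, and presented this as an indication that the two classes agree. For that compact case the agreement is recorded in \cite[Theorem 2.6]{CL2}, but we know of no proof that compares the two global structures. For surfaces, Moore \cite{Moore} studied why the Cayley and complex deformations of a complex surface coincide. We know of no earlier comparison of virtual classes in case $(S)$, or of reduced classes in either case. Theorem \ref{thm:reduced} is a real, half dimensional analogue of the description of reduced curve counts by twistor families \cite{BL,KT}.

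Oh and Thomas \cite[Theorem 4]{OT2} compared their cycle with that of Borisov and Joyce for projective $M$, and Karpov \cite{Karpov} extended the Borisov--Joyce construction to derived analytic spaces. These results concern constructions from shifted symplectic structures. We use two ideas of \cite{OT2}: smooth functions on a nonreduced scheme, and a global chart obtained from the truncated obstruction theory. Our admissible subbundles are those of \cite{BJ}. Comparing an analytic and an algebraic class through a normal cone goes back to Siebert \cite{Siebert}. Steffens \cite{Steffens} and Pardon \cite{Pardon} showed that the manifold of solutions of a regular elliptic problem also classifies solutions over singular bases. We need an elementary case of this principle, which we prove as Lemma \ref{lem:regular}.
\end{rmk}

\subsubsection{A sketch of the proof}

Locally, $M$ is the zero scheme of a holomorphic section $s$ of a quadratic bundle with $q(s)=0$, and $\cM$ is the zero set of the real part $s^+$. The local models from gauge theory and from derived algebraic geometry depend on unrelated choices, and we do not match them. We use the universal family over $M$ instead. After a choice of Hermite--Einstein metrics in case $(B)$, it is a family of solutions of the elliptic equation over the possibly nonreduced scheme $M$. It is therefore classified by a map from $M$ to any Kuranishi model of $\cM$. The section of that model then lies in the ideal of $M$, so it has a leading term on the normal cone. Modulo the image of the linearization, this leading term is the self-dual part of the classical obstruction class, and it can be computed one point at a time.

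A Kuranishi model with such a map and such a leading term will be called a \emph{real form} of $\EE$. Since the normal cone is isotropic, the leading term of a real form has no nontrivial zero on it. So we can interpolate between two sections with the same leading term without creating zeros near $M$. A convexity argument removes the dependence on the choice of self-dual parts. Hence all real forms are isotopic. One of them is built directly from $\EE$, and deformation to the normal cone computes its class.

\subsubsection{Scope}

The theorems concern smooth instantons and smooth embedded submanifolds, and we construct no analytic compactification. They give numerical invariants on compact components of $M$. In general they identify the analytic class with the restriction of the algebraic cycle to the locus of slope stable bundles or smooth surfaces.

\subsection{Overview of contents}

\subsubsection*{Section 2}
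We define smooth maps from a scheme to a Kuranishi model and their obstruction maps. We then prove a criterion for two such models to be isotopic.

\subsubsection*{Section 3}
We introduce real forms, prove that they are unique up to isotopy, and compute their virtual class. We show that the Borisov--Joyce derived manifolds are real forms, and we give a criterion for a Fredholm problem to be one.

\subsubsection*{Section 4}
We verify the criterion for instantons and Cayley submanifolds, first on $X$ and then over a positive slice.

\subsubsection*{Appendix}
We express the localized square root Euler class as a Thom class, without assuming compactness.

\subsection*{Notation and conventions}
\addcontentsline{toc}{subsection}{\protect\numberline{}Notation and conventions}
\begin{itemize}
\item $M$ is a quasi-projective scheme over $\C$. We fix a closed embedding $M\subset A$ in a smooth quasi-projective variety, with ideal $I$. We also fix an algebraic vector bundle $G$ on $A$ with a section $g$ whose zero scheme is $M$.
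\item Vector bundles and bundle maps over $|M|$ are \emph{smooth} if they are locally restrictions of smooth ones on $A$. We extend them to neighbourhoods of $|M|$, and we shrink such neighbourhoods, without comment.
\item A real subspace of a complex quadratic space $(H,q)$ is \emph{negative} or \emph{positive} if $\re q$ is negative or positive definite on it. For nondegenerate $q$, the maximal negative subspaces have real dimension $\dim_\C H$ and form a contractible space.
\item $\Th(W)$ is the Thom class of a real vector bundle $W$, and $\cl$ is the cycle class map to Borel--Moore homology \cite[Chapter 19]{Fulton}.
\end{itemize}

\section{Preliminaries on smooth charts for schemes}

This section does not use an obstruction theory. Its main result is Proposition \ref{prop:compare}.

\subsection{Smooth maps out of a scheme}

Let $Y$ be a finite dimensional manifold, a Hilbert manifold, or a manifold of smooth sections or submanifolds. In the last case, a smooth map from a finite dimensional manifold to $Y$ means a smooth family.

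\begin{defn}
Let $V\subset A$ be open. Smooth maps $f,f':V\to Y$ are \emph{congruent}, written $f\equiv f'$, if near each point of $|M|\cap V$ we can write
\[ f(x)=\Psi(x,0),\qquad f'(x)=\Psi(x,g(x)) \]
for a smooth map $\Psi$ defined near the zero section of $G$. A \emph{smooth map} $j:M\to Y$ is a section of the sheaf of congruence classes on $|M|$. Its local representatives are called \emph{extensions} of $j$.
\end{defn}

By Hadamard's lemma, congruence means in a chart of $Y$ that $f'-f=Bg$ for a smooth family $B$ of real linear maps. So it is an equivalence relation, it is preserved by smooth maps, and it depends only on $I$. Holomorphic maps that agree on $M$ are congruent. Thus the definition is independent of the embedding, and we may also use local analytic embeddings. A smooth map $j$ has a derivative $dj$ on each Zariski tangent space $T_mM$.

If $Y$ is finite dimensional, then $j$ has an extension to a neighbourhood of $|M|$. To see this, embed $Y$ in a Euclidean space, patch local extensions with a partition of unity, and retract onto $Y$.

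\begin{cons}[Obstruction maps]\label{cons:ob}
For $m\in|M|$ with maximal ideal $\mathfrak m$, put
\[ \fn_m=(I/\mathfrak mI)^*\subset G_m,\qquad \delta=dg:T_mA\longrightarrow\fn_m,\qquad T^1_m=\coker\delta. \]
The kernel of $\delta$ is $T_mM$. Let $C_m\subset\fn_m$ be the fibre of the normal cone $C_{M/A}$. As a set it consists of the limits of sequences $z_kg(x_k)$ with $z_k\in\C$ and $x_k\to m$. It is stable under complex scalars and under translation by $\im\delta$. Let $\fc_m\subset T^1_m$ be its image. The pair $(T^1_m,\fc_m)$ is independent of the embedding \cite[Section 3]{BF}.

If $h=Bg$ is a vector valued function congruent to zero, its \emph{normal part} is
\[ \nu(h)=B(m)|_{\fn_m}. \]
This does not depend on $B$. Indeed, suppose that $\sum a_ig_i+b_i\bar g_i=0$ with $a_i,b_i$ smooth. Take Taylor series at $m$ and set the antiholomorphic coordinates to zero. We find that $\sum a_i(m)g_i$ lies in $\mathfrak mI$ after completion, and hence before. So $a(m)$ annihilates $\fn_m$, and conjugation deals with $b$. We have $\nu(h)\circ\delta=dh$, and Hadamard's lemma gives
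\begin{equation}\label{eq:chain}
\nu(\Theta f'-\Theta f)=d\Theta\circ\nu(f'-f)
\end{equation}
whenever $f\equiv f'$ and $\Theta$ is smooth.

Now let $\sigma$ be a section of a vector bundle on $Y$, and let $j:M\to Y$ be a smooth map with $\sigma j=0$. This means that $\sigma f\equiv0$ for extensions $f$ of $j$. Then $\nu(\sigma f)$ induces a real linear map
\[ \ob_\sigma:T^1_m\longrightarrow\coker d\sigma. \]
By \eqref{eq:chain} it is independent of $f$. It is independent of the embedding because $\nu$ commutes with pullback along holomorphic maps of ambient spaces that restrict to the identity of $M$.
\end{cons}

\begin{lem}\label{lem:regular}
Let $\Theta$ be one of the following maps, and let $U=\Theta^{-1}(0)$.
\begin{enumerate}[$(1)$]
\item A submersion with finite dimensional fibres from an open subset of a Hilbert space to a Hilbert space.
\item A nonlinear elliptic operator on smooth sections over a closed manifold, depending on finitely many parameters, whose total linearization is surjective.
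\end{enumerate}
Then every smooth map $j$ from $M$ to the domain of $\Theta$ with $\Theta j=0$ factors uniquely through $U$.
\end{lem}
\begin{proof}
The assertion is local. Choose a continuous linear map $p$ to a finite dimensional space such that $(\Theta,p)$ has invertible derivative at $j(m)$. In case $(2)$ we work in Sobolev completions of high order. Then $(\Theta,p)$ is a local diffeomorphism and $p$ is a chart on $U$, which gives uniqueness.

Let $f$ extend $j$, and write $\Theta f=Bg$. Define $\Psi$ by
\[ \Theta\Psi(x,v)=B(x)v,\qquad p\Psi(x,v)=pf(x). \]
In case $(2)$, elliptic regularity shows that $\Psi$ is a smooth family of smooth sections. Now $\Psi(x,g(x))=f(x)$, while $\Psi(x,0)$ lies in $U$.
\end{proof}

\subsection{Charts and isotopies}

A \emph{Kuranishi model} $\K=(U,W,\sigma)$ consists of a finite dimensional manifold, a real vector bundle on it, and a smooth section. Its tangent complex is $\TT_\K=[d\sigma:TU\to W]$ on $\sigma^{-1}(0)$. An \emph{orientation} of $\K$ is an orientation of $\det TU\otimes\det W^*$ there. At a point, this is the same as an orientation of $\det\ker d\sigma\otimes(\det\coker d\sigma)^*$. An oriented model has the virtual class
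\[ [\K]^{\vir}=\sigma^*\Th(W)\cap[U]\in H^{\BM}_{\dim U-\rk W}(\sigma^{-1}(0);\Z). \]

\begin{defn}\label{defn:isotopy}
An \emph{isotopy} is a finite chain of moves of the following two kinds, and their inverses.
\begin{enumerate}[$(1)$]
\item A \emph{stabilization} embeds $(U,W,\sigma)$ in $(U',W',\sigma')$ as a submanifold with a subbundle. We require that $\sigma'|_U=\sigma$, that the zero sets agree, and that $d\sigma':TU'/TU\to W'/W$ is invertible along the zero set. Isomorphisms and shrinkings are special cases.
\item A \emph{homotopy} is a smooth path of sections $\sigma_t$, for $t\in[0,1]$, whose zero set is independent of $t$.
\end{enumerate}
\end{defn}

A stabilization induces an equivalence of derived zero loci, and a homotopy defines a derived bordism. Both moves transport orientations. They preserve the virtual class, by the multiplicativity and homotopy invariance of Thom classes.

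\begin{defn}
A \emph{chart} for $M$ is a Kuranishi model $(U,W,\sigma)$ with a smooth map $j:M\to U$ such that the following hold.
\begin{enumerate}
\item[$(C1)$] We have $\sigma j=0$, and $dj:T_mM\to\ker d\sigma$ is an isomorphism for every $m$.
\item[$(C2)$] For every $m$, the map $\ob_\sigma$ has no zero on $\fc_m\setminus\{0\}$.
\item[$(C3)$] The map $j$ is a homeomorphism from $|M|$ to $\sigma^{-1}(0)$.
\end{enumerate}
Isotopies between charts are required to induce the identity of $|M|$.
\end{defn}

The last condition is nearly automatic, even in families.

\begin{lem}\label{lem:isolated}
Let $j:M\to U$ be injective on points. Let $\sigma_t$, $t\in[0,1]$, be a smooth path of sections satisfying $(C1)$ and $(C2)$, where the congruences $\sigma_tj=0$ hold with coefficients smooth in $t$. After shrinking $U$, condition $(C3)$ holds for all $t$.
\end{lem}
\begin{proof}
Fix $m$. Embed a neighbourhood of $m$ in a complex manifold $V$ with $T_mV=T_mM$, and let $g$ denote generators of its ideal. For this embedding $\fc_m=C_m$. An extension $f:V\to U$ of $j$ is an immersion at $m$. So we can identify a neighbourhood of $j(m)$ with a neighbourhood of $(m,0)$ in $V\times R$, for a vector space $R$, with $f(x)=(x,0)$. Then
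\[ \sigma_t(x,r)=B_t(x)g(x)+D_t(x,r)r, \]
and $D_t(m,0)$ is injective by $(C1)$.

Suppose that $(t_k,x_k,r_k)\to(t,m,0)$ is a sequence of zeros with $(g(x_k),r_k)\neq0$. Normalize these vectors and pass to a subsequence. We obtain a nonzero pair $(v,r)\in C_m\times R$ with $B_t(m)v+D_t(m,0)r=0$. Then $\ob_{\sigma_t}(v)=0$, so $v=0$ by $(C2)$, and hence $r=0$. This is a contradiction.

Thus every zero sufficiently near $j(m)$ is the image of a point of $|M|$ near $m$, uniformly in $t$. So $j$ is an open embedding into each zero set. Replace $U$ by the union of the neighbourhoods just found.
\end{proof}

\begin{prop}\label{prop:compare}
Let $\K_0,\K_1$ be charts for $M$. Let $\rho:\TT_{\K_0}\to\TT_{\K_1}$ be a smooth chain map that is a quasi-isomorphism at every point. Suppose that $\rho$ induces multiplication by a fixed sign $\epsilon$ on every $T_mM$, and that $H^1(\rho)\circ\ob_{\sigma_0}=\ob_{\sigma_1}$ on every $\fc_m$. Then $\K_0$ and $\K_1$ are isotopic. The isotopy transports orientations by the identity on $T_mM$ and by $H^1(\rho)$ on cokernels.
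\end{prop}

Allowing the sign $\epsilon$ will make sign conventions in deformation theory irrelevant. We first move both charts to the same ambient space.

\begin{lem}\label{lem:ambient}
Let $\K=(U,W,\sigma)$ be a chart for $M$. For all large $n$, it can be stabilized to a chart whose manifold is a neighbourhood of $M\times0$ in $A\times\C^n$, with $j$ the inclusion. The resulting inclusion of tangent complexes has a smooth chain retraction.
\end{lem}
\begin{proof}
There is a smooth map $h:U\to A$ such that $hj$ is the inclusion of $M$. Locally this is clear from the coordinates $V\times R$ in the previous proof. By $(C3)$, the local choices can be patched with a partition of unity and a retraction onto $A$.

Let $f$ be an extension of $j$ to a neighbourhood of $|M|$ in $A$. The map $M\to A\times U$ factors through the graph of $h$ and through the graph of $f$. Identify a tubular neighbourhood of the first graph with a vector bundle $R\to U$. Then $(R,W\oplus R,\sigma\oplus\id)$ is a stabilization of $\K$, defined near $|M|$ in $A\times U$.

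A tubular neighbourhood of the second graph identifies this manifold with an open subset of a vector bundle $R'$ over a neighbourhood of $|M|$ in $A$. It takes $M$ into the zero section. Stabilize in the same way by a complement to $R'$ in the trivial bundle $\C^n$. The bundle projections provide the retraction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Apply Lemma \ref{lem:ambient} and replace $A$ by $A\times\C^n$. We may then assume that both charts are defined near $|M|$ in $A$, with $\sigma_i=B_ig$ for smooth real linear maps $B_i:G\to W_i$. Choose a Hermitian metric on $T_A$.

The map $\rho^0-\epsilon$ vanishes on $\ker d\sigma_0$, so at each point it factors through $d\sigma_0$. By continuity and a partition of unity, there is a smooth map $h:W_0\to T_A$ with $\|\rho^0-\epsilon-h\,d\sigma_0\|<1$ on $|M|$. Replace $(\rho^0,\rho^1)$ by the homotopic chain map $(\rho^0-h\,d\sigma_0,\ \rho^1-d\sigma_1h)$. Now $\|\rho^0-\epsilon\|<1$, so $\rho^0$ is invertible. Since $\rho$ is a quasi-isomorphism, $\rho^1$ is invertible too. Use it to identify $W_0$ with $W_1$. We then have
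\begin{equation}\label{eq:match}
d\sigma_0=d\sigma_1\circ\rho^0,\qquad (B_0-B_1)(C_m)\subset\im d\sigma_1.
\end{equation}

Let $z$ run from $1$ to $0$ along a semicircle on which $|1-2z|=1$. Using the complex structure of $G$, put
\[ \sigma^z=B_1g+(B_0-B_1)(zg). \]
This is a path from $\sigma_0$ to $\sigma_1$, and
\[ d\sigma^z=d\sigma_1\circ\big(1+(\epsilon-1)z+(\rho^0-\epsilon)z\big). \]
The scalar $1+(\epsilon-1)z$ has modulus one, and the remaining term has norm less than one. So the operator in parentheses is invertible, and it acts on $T_mM$ as a scalar. Hence $\ker d\sigma^z=T_mM$ and $\im d\sigma^z=\im d\sigma_1$.

Since $C_m$ is stable under complex scalars, \eqref{eq:match} shows that $\ob_{\sigma^z}=\ob_{\sigma_1}$ on $\fc_m$. By Lemma \ref{lem:isolated}, the path is a homotopy. The kernel and cokernel at each point are constant along it, which gives the assertion about orientations.
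\end{proof}

\section{Real forms of symmetric obstruction theories}

\subsection{Real forms}

Let $\EE\to\tau^{\geq-1}\LL_M$ be a three-term symmetric obstruction theory of rank $\vd$ whose normal cone is isotropic. We recall what we need from \cite[Section 4]{OT1}. There is a resolution
\[ \EE^\vee=[\,T\xrightarrow{\ a\ }E\xrightarrow{\ a^*\ }T^*\,] \]
by algebraic vector bundles in degrees $0,1,2$, where $E$ has a nondegenerate quadratic form $q$. It can be chosen so that the map $\EE\to[I/I^2\to\Omega_A|_M]$ is a chain map. The chain map is given by $\phi:T_A|_M\to T$ and a section $\bar s$ of $E\otimes I/I^2$. At each point we regard $\bar s$ as a map $\fn_m\to E_m$, so that $\bar s\delta=a\phi$ and $a^*\bar s=0$. It induces
\[ \ob:T^1_m\longrightarrow\Ob_m=\ker a^*/\im a, \]
and $q$ induces a nondegenerate form on $\Ob_m$. We shall use only the following properties of these data.
\begin{enumerate}
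\item[$(P1)$] The map $\phi$ identifies $T_mM$ with $\ker a$.
\item[$(P2)$] Let $T_A$ act on $C_{M/A}\times_MT$ by $u\cdot(v,t)=(v+\delta u,t-\phi u)$. On closed points, $(v,t)\mapsto\bar sv+at$ is a $T_A$-torsor over a closed cone $C\subset E$. There is a cycle $[C]$ on this cone which pulls back to $[C_{M/A}\times_MT]$.
\item[$(P3)$] The form $q$ vanishes at all closed points of $C$.
\end{enumerate}
Here $C$ is the Behrend--Fantechi cone of the truncation $[E^*\to T^*]$. By $(P2)$ and $(P3)$, the map $\ob$ takes $\fc_m\setminus\{0\}$ to nonzero isotropic vectors.

Choose a smooth splitting $E=E_+\oplus iE_+$ with $q$ real and positive definite on $E_+$. Write $e\mapsto e^+$ for the projection to $E_+$. An orientation of $\EE$ is equivalent to an orientation of $E_+$. If $\tau$ denotes the tautological section of $E$ over $C$, the Oh--Thomas cycle is
\begin{equation}\label{eq:OT}
[M]^{\vir}=\sqrt e(E,\tau)\cap[C].
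\end{equation}

\begin{defn}
A \emph{real form} of $\EE$ is a chart $\K=(U,W,\sigma)$ for $M$, together with a sign $\epsilon$ and real linear maps $\rho_m:\Ob_m\to\coker d\sigma$ for $m\in|M|$, such that the following hold.
\begin{enumerate}
\item[$(R1)$] Locally on $|M|$ there is a smooth chain map $[T\to E]\to\TT_\K$ which induces $\epsilon\,dj$ on $T_mM$ and $\rho_m$ on $\Ob_m\subset\coker a$ at each point.
\item[$(R2)$] We have $\rho_m\circ\ob=\ob_\sigma$ on $\fc_m$.
\item[$(R3)$] The map $\rho_m$ is surjective, and its kernel is a maximal negative subspace of $\Ob_m$.
\end{enumerate}
\end{defn}

A negative subspace contains no nonzero isotropic vector. So $(R2)$ and $(R3)$ already imply $(C2)$.

\begin{rmk}[Orientations]\label{rmk:orient}
The space $T_mM$ is complex. By $(R3)$, an orientation of a real form at $m$ is therefore an orientation of the quotient of $\Ob_m$ by a maximal negative subspace. Since these subspaces form a contractible space, there is a canonical bijection between the orientations at $m$ of any two real forms. The next theorem shows that this bijection is continuous in $m$.
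\end{rmk}

\begin{thm}[Uniqueness of real forms]\label{thm:unique}
Let $\EE$ be as above.
\begin{enumerate}[$(1)$]
\item Real forms of $\EE$ exist. Any two are isotopic, by an isotopy inducing the bijections of Remark \ref{rmk:orient}.
\item The orientations of a real form $\K$ correspond to those of $\EE$, and
\[ [\K]^{\vir}=(\tau^+)^*\Th(E_+)\cap\cl[C]\quad\text{in }H^{\BM}_{\vd}(|M|;\Z). \]
\item After inverting $2$, this class equals $\cl\,[M]^{\vir}$.
\end{enumerate}
\end{thm}

The proof occupies the next two subsections.

\subsection{Existence and uniqueness}

We start with a global complex section whose derivative is $a$. This is a smooth variant of the global complex Kuranishi chart of \cite{OT2}.

\begin{cons}\label{cons:standard}
Choose a smooth complex linear map $B:G\to E$ that restricts to $\bar s$ on every $\fn_m$. Such maps exist locally, because $G^*$ surjects onto $I/I^2$, and they can be patched. By $(P1)$, the bundle map $(\delta,\phi):T_A\to G\oplus T$ is injective over $|M|$. So there are smooth complex linear maps $B':G\to T_A$ and $\beta:T\to T_A$ with
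\begin{equation}\label{eq:leftinv}
B'\delta-\beta\phi=\id.
\end{equation}
Extend these data to a neighbourhood $A'$ of $|M|$, and let $\widetilde A$ be the total space of $T$ over $A'$. On $\widetilde A$ define sections of $E$ and $T_A$ by
\[ s(x,t)=Bg(x)+at,\qquad \kappa(x,t)=B'g(x)+\beta t. \]

By \eqref{eq:leftinv}, we have $d\kappa(u,-\phi u)=u$ along $|M|$. Hence $U_0=\kappa^{-1}(0)$ is a manifold near $|M|$. The map $(u,t)\mapsto\phi u+t$ identifies $TU_0$ with $T$ over $|M|$, and then $ds=a$. By Lemma \ref{lem:regular}, the zero section $M\to\widetilde A$ factors through a map $j_0:M\to U_0$. We have $sj_0=0$ and $dj_0=\phi$, and \eqref{eq:chain} gives $\ob_s=\ob$.
\end{cons}

Call a smooth real subbundle $\Xi\subset E$ \emph{admissible} if $\rk_\R\Xi=\rk_\C E$ and $\Xi\cap\ker a^*$ is negative at every point. For example, $iE_+$ is admissible.

\begin{lem}\label{lem:admissible}
For admissible $\Xi$, the model $\K_\Xi=(U_0,E/\Xi,s\bmod\Xi)$ is a real form after shrinking $U_0$. Any two such models are related by a homotopy through real forms.
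\end{lem}
\begin{proof}
Fix a point, and put $h=\dim_\C\Ob_m=\rk_\C E-2\rk_\C a$. Since $\im a\subset\ker a^*$ is isotropic, it meets $\Xi$ in zero. This gives $(C1)$. It also shows that $\Xi\cap\ker a^*$ embeds in $\Ob_m$ as a negative subspace, so its dimension is at most $h$. On the other hand, $\ker a^*$ has real codimension $2\rk_\C a$ in $E$. So the dimension is exactly $h$, and $\Xi+\ker a^*=E$. This is $(R3)$ for the projection $E\to E/\Xi$. Conditions $(R1)$ and $(R2)$ hold by construction, and Lemma \ref{lem:isolated} gives $(C3)$.

For the second assertion, choose a Hermitian metric on $T^*$. For $\lambda\geq0$ consider the real quadratic form
\[ Q_\lambda(e)=\re q(e)-\lambda|a^*e|^2. \]
A vector in its radical is $\re q$-orthogonal to $\ker a^*$, so it lies in $\im a$. It is then killed by $a^*$, so it lies in the radical of $\re q$ and is zero. Thus $Q_\lambda$ is nondegenerate for all $\lambda$, and it has the same signature as $\re q$.

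Let $\Xi_0,\Xi_1$ be admissible. By compactness of their unit spheres, $Q_\lambda$ is negative definite on both for $\lambda$ large, locally uniformly on $|M|$. Choose a smooth function $\lambda$ with this property. The $Q_\lambda$-orthogonal complement $\Xi_0^\perp$ is positive definite for $Q_\lambda$, and $\Xi_1$ is the graph of a map $L:\Xi_0\to\Xi_0^\perp$. For $t\in[0,1]$ the graph $\Xi_t$ of $tL$ is negative definite for $Q_\lambda$, hence admissible. Identify each $E/\Xi_t$ with $\Xi_0^\perp$ and apply Lemma \ref{lem:isolated}.
\end{proof}

We call $\K_{\mathrm{std}}=\K_{iE_+}=(U_0,E_+,s^+)$ the \emph{standard real form}.

\begin{proof}[Proof of Theorem \ref{thm:unique}$(1)$]
Let $\K=(U,W,\sigma)$ be a real form. We show that it is isotopic to $\K_{\mathrm{std}}$. The conditions on the chain map in $(R1)$ are preserved by convex combinations. A partition of unity therefore gives a global chain map $\rho:[T\to E]\to\TT_\K$ satisfying them.

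We may assume that $\rho^0$ and $\rho^1$ are surjective. To arrange this, replace $(T,E,a,U_0,s)$ by
\[ \big(T\oplus\C^n,\quad E\oplus\C^n\oplus(\C^n)^*,\quad (a,\id,0),\quad U_0\times\C^n,\quad (s,\id,0)\big), \]
with the hyperbolic form on $\C^n\oplus(\C^n)^*$. This stabilizes the standard real form and leaves $\Ob_m$ unchanged, and Lemma \ref{lem:admissible} still applies. For $n$ large, extend $\rho^0$ by a surjection $\C^n\to TU$. Extend $\rho^1$ by $d\sigma\circ\rho^0$ on $\C^n$ and by a surjection $(\C^n)^*\to W$.

Since $\rho^0$ is injective on $\ker a$, the map $a$ embeds $\ker\rho^0$ as a subbundle of $\ker\rho^1$. Let $\Xi$ be a smooth complement to it in $\ker\rho^1$. The induced map
\[ \bar\rho:[T\to E/\Xi]\longrightarrow\TT_\K \]
is surjective with acyclic kernel, so it is a quasi-isomorphism. Comparing kernels gives $\Xi\cap\im a=0$. By $(R3)$, the map $\Ob_m\to E/(\Xi+\im a)$ is onto, and its kernel $\Xi\cap\ker a^*$ is maximal negative. Thus $\Xi+\ker a^*=E$, and
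\[ \rk_\R\Xi=\dim_\C\Ob_m+2\rk_\C a=\rk_\C E. \]
So $\Xi$ is admissible.

Proposition \ref{prop:compare}, applied to $\bar\rho$, gives an isotopy from $\K_\Xi$ to $\K$. Lemma \ref{lem:admissible} gives one from $\K_\Xi$ to $\K_{\mathrm{std}}$. Along the first the negative subspace of $\Ob_m$ is fixed, and along the second it varies continuously. Hence both induce the bijections of Remark \ref{rmk:orient}.
\end{proof}

\begin{rmk}\label{rmk:scale}
Multiplying $q$ by $c^2\in\C^*$ replaces the standard real form by $(U_0,E_+,(cs)^+)$. A path from $1$ to $c$ in $\C^*$ gives a homotopy between the two. The cycle \eqref{eq:OT} is also unchanged, since multiplication by $c$ is an isometry between the two forms that preserves $[C]$. So we may rescale the duality form by a nonzero constant, provided we carry orientations along.
\end{rmk}

\subsection{The virtual class}

\begin{proof}[Proof of Theorem \ref{thm:unique}$(2)$ and $(3)$]
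By $(1)$ we may take $\K=\K_{\mathrm{std}}$. Its tangent complex is $[T\to E_+]$ with $T$ complex, so its orientations are those of $E_+$. We compute with its stabilization $(\widetilde A,E_+\oplus T_A,(s^+,\kappa))$. Over $A'$ define
\[ \Lambda:G\oplus T\longrightarrow E_+\oplus T_A,\qquad \Lambda(v,t)=\big((Bv+at)^+,\ B'v+\beta t\big). \]
By $(P2)$ and \eqref{eq:leftinv}, the map
\begin{equation}\label{eq:triv}
|C_{M/A}\times_MT|\longrightarrow|C\times_MT_A|,\qquad (v,t)\longmapsto(\bar sv+at,\ B'v+\beta t)
\end{equation}
is a continuous trivialization of a $T_A$-torsor. It preserves fundamental classes, since locally it is isotopic to an algebraic trivialization. It takes $\Lambda$ to $\tau^+\oplus\id$. By $(P3)$, then, $\Lambda$ has no nontrivial zero on $C_m\times T_m$. The description of $C_m$ by limits shows that, after shrinking $A'$, it has no nontrivial zero on $\C g(x)\oplus T_x$ for any $x\in A'$.

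Let $\mathcal D\subset G\times\C$ be the closure of $\{(g(x)/z,z):x\in A,\ z\neq0\}$. This is the deformation to the normal cone. It is flat over $\C$, its fibre at $1$ is the graph of $g$, and its fibre at $0$ is $C_{M/A}$. Let $Y$ be the total space of $T$ over the part of $\mathcal D$ above $A'$. We have just shown that the zero set of $\Lambda$ in $Y$ is $|M|\times\C$.

Choose a closed disc $\mathbb D\subset\C$ containing $0$ and $1$. The classes $[Y_0]$ and $[Y_1]$ of the fibres agree in the Borel--Moore homology of $Y|_{\mathbb D}$. Indeed, each is the cap product of $[Y]$ with the pullback of the generator of $H^2(\C,\C\setminus\mathbb D)$, by \cite[Section 19.1]{Fulton}. Cap with $\Lambda^*\Th(E_+\oplus T_A)$ and push forward along the proper map $|M|\times\mathbb D\to|M|$. The fibre $Y_1=\widetilde A$ gives $[\K]^{\vir}$. By \eqref{eq:triv} and the Thom isomorphism for $T_A$, the fibre $Y_0$ gives $(\tau^+)^*\Th(E_+)\cap\cl[C]$. This proves $(2)$.

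If $\vd$ is even, $(3)$ follows from \eqref{eq:OT} and Proposition \ref{prop:sqrt}. If $\vd$ is odd, then $E_+$ has odd rank. Multiplication by $-1$ reverses its Thom class, preserves $[C]$ and fixes $|M|$. So the class in $(2)$ is killed by $2$.
\end{proof}

\subsection{Borisov--Joyce derived manifolds}

Suppose that $\EE$ is induced by a $(-2)$-shifted symplectic derived scheme with truncation $M$. We recall the output of \cite[Sections 3.1--3.5]{BJ}.

Standard form presentations of the derived scheme give complex manifolds $V_J$, holomorphic bundles $E_J,F_J$, and maps $s_J\in\Gamma(E_J)$ and $t_J:E_J\to F_J$. The zero scheme of $s_J$ is open in $M$. On it, $\EE^\vee$ is represented by $[TV_J\to E_J\to F_J\to\cdots]$, and the map to the cotangent complex is given by $s_J$. Borisov and Joyce choose open sets $U_J\subset V_J$ and real subbundles $E_J^-\subset E_J$ satisfying their condition $(*)$. It says that along $|M|$,
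\[ E_J^-\cap\im ds_J=0,\qquad t_J(E_J^-)=t_J(E_J), \]
and that $E_J^-\cap\ker t_J$ is maximal negative in $\Ob_m$. The models $(U_J,E_J/E_J^-,s_J\bmod E_J^-)$ form a Kuranishi atlas on $|M|$, with coordinate changes induced by the morphisms between the presentations. Their derived manifold is the one defined by this atlas.

The tangent spaces of this derived manifold are the $T_mM$, whose dimension is bounded. By Joyce's embedding theorem \cite[Section 4]{Joyce}, a derived manifold with this property is equivalent to the derived zero locus of a single Kuranishi model. Let $\K_{\mathrm{BJ}}$ be such a model.

\begin{prop}\label{prop:BJ}
The model $\K_{\mathrm{BJ}}$ is a real form of $\EE$.
\end{prop}
\begin{proof}
On a member of the atlas, let $j$ be the inclusion and let $\rho_m$ be induced by $E_J\to E_J/E_J^-$. Locally on $M$, the two representatives of $\EE^\vee$ are related by a chain map, which gives $(R1)$ with $\epsilon=1$. The obstruction theory is given by $s_J$, which gives $(R2)$. Condition $(*)$ gives $(C1)$ and $(R3)$. The coordinate changes of the atlas induce the identity on $M$ and on $\Ob_m$, so they preserve $j$ and $\rho_m$.

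It remains to transport these data to $\K_{\mathrm{BJ}}$. An equivalence from a model with section $\sigma$ to one with section $\sigma'$ is locally given by a smooth map $f$ and a bundle map $\hat f$ with $\hat f\sigma=f^*\sigma'+O(\sigma^2)$. Along the zero set, $(df,\hat f)$ is a quasi-isomorphism. A $2$-isomorphism changes $f$ by $O(\sigma)$ and this quasi-isomorphism by a chain homotopy. Since $\sigma j=0$, a term $O(\sigma)$ does not change $fj$, and a term $O(\sigma^2)$ has zero normal part. So $j$ and $\rho_m$ are well defined on $\K_{\mathrm{BJ}}$, and they satisfy the same local conditions there.
\end{proof}

\subsection{Fredholm problems}

By a \emph{Fredholm problem} we mean a section $\fs$ of a bundle $\cF\to\cB$ of one of the following two kinds. Each kind comes with a Fr\'echet space $\mathcal W$ of sections of $\cF$ that surjects onto $\coker d\fs$ at every zero.
\begin{enumerate}[$(1)$]
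\item $\cB$ is a separable Hilbert manifold, $\cF$ is a Hilbert bundle, and $\fs$ is Fredholm. Choose countably many sections with locally finite supports that span all the cokernels. Let $\mathcal W=\R^{\mathbb N}$ parametrize their linear combinations.
\item $\mathsf t$ is a section of a vector bundle $\mathsf Q$ over an open subset of a bundle of oriented Grassmannians of a manifold. The space $\cB$ consists of the compact connected oriented submanifolds $S$ whose Gauss lift $\gamma_S$ lies in that subset. We put $\cF_S=\Gamma(\gamma_S^*\mathsf Q)$ and $\fs(S)=\gamma_S^*\mathsf t$, and we assume that $\fs$ is elliptic at its zeros. Here $\mathcal W=\Gamma(\mathsf Q)$. We also allow finitely many additional parameters.
\end{enumerate}
In the second case a chart of $\cB$ consists of small sections of a normal bundle, and $\fs$ is a first order differential operator in that chart.

Suppose that $W$ is a finite dimensional space with a linear map $\iota:W\to\mathcal W$ that surjects onto the cokernels over an open subset $Z$ of $\fs^{-1}(0)$. Near $Z\times0$, the set
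\[ U=\{(y,w)\in\cB\times W:\ \fs(y)=\iota_y(w)\} \]
is a finite dimensional manifold. For problems of the second kind this follows from the implicit function theorem in Sobolev completions and elliptic regularity. The smooth structures from different charts agree, because in each of them the smooth maps to $U$ are the smooth families of solutions. With $\sigma(y,w)=w$, the triple $(U,W,\sigma)$ is the \emph{Kuranishi model} of $Z$. Enlarging $W$ stabilizes it, so its isotopy class and virtual class are independent of $W$. This is the meaning of $[\cM]^{\vir}$ in the introduction.

\begin{prop}\label{prop:fredholm}
Let $\fs$ be a Fredholm problem, and let $j:M\to\cB$ be a smooth map that is injective on points. Suppose that $(C1)$ and $(R1)$--$(R3)$ hold with $(\cB,\cF,\fs)$ in place of $(U,W,\sigma)$. Then $j$ is a homeomorphism from $|M|$ onto an open subset of $\fs^{-1}(0)$. This subset has a Kuranishi model, which is a real form of $\EE$.
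\end{prop}
\begin{proof}
We first find $W$. Stratify $|M|$ by finitely many smooth varieties on which $\dim\Ob_m$ is constant. By $(R3)$, the cokernels form a smooth vector bundle over each stratum. The unit spheres of the dual bundles form a finite union $\Sigma$ of manifolds, of dimension at most $d$, say. Each point of $\Sigma$ defines a nonzero functional on $\mathcal W$. For a compact subset of $\Sigma$, consider the tuples in $\mathcal W^{d+1}$ that are annihilated by none of its points. They form an open set, which is dense by Sard's theorem. By Baire's theorem one tuple works for all of $\Sigma$. It defines $\iota$ on $W=\R^{d+1}$.

By Lemma \ref{lem:regular}, the map $(j,0)$ factors through a smooth map $M\to U$, on which $\sigma$ vanishes. Along $|M|$ we have an exact sequence
\[ 0\longrightarrow TU\longrightarrow T\cB\oplus W\xrightarrow{\ d\fs-\iota\ }\cF\longrightarrow0. \]
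Thus the projection to $T\cB$ and $\iota$ form a quasi-isomorphism $[TU\to W]\to[T\cB\to\cF]$. If $(y,w)$ is an extension of $M\to U$, then $y$ extends $j$ and $\iota\,\nu(w)=\nu(\fs y)$. So this quasi-isomorphism takes $\ob_\sigma$ to $\ob_\fs$. Hence $(C1)$, $(R2)$ and $(R3)$ hold for $(U,W,\sigma)$.

Let $(r^0,r^1):[T\to E]\to[T\cB\to\cF]$ be a local chain map as in $(R1)$. By surjectivity we can locally write $r^1=d\fs\circ h+\iota\rho^1$ with $h:E\to T\cB$ and $\rho^1:E\to W$ smooth. Put $\rho^0=(r^0-ha,\ \rho^1a)$. This map takes values in $TU$, and $(\rho^0,\rho^1)$ is a chain map lifting $(r^0,r^1)$ up to the homotopy $h$. This proves $(R1)$. The remaining assertions follow from Lemma \ref{lem:isolated}.
\end{proof}

\section{Application: instantons and Cayley submanifolds}

We return to the situation of the introduction.

\subsection{Dolbeault complexes and obstruction classes}

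We collect three facts that serve in both cases. The first will give $(R1)$.

\begin{lem}\label{lem:dolbeault}
Let $\pi:\mathcal Y\to M$ be a smooth projective morphism and $\mathcal V$ a vector bundle on $\mathcal Y$. Let $K^\bullet\cong R\pi_*\mathcal V$ be a bounded complex of vector bundles. Then there is a smooth family of chain maps $K^\bullet_m\to\Omega^{0,\bullet}(\mathcal Y_m,\mathcal V_m)$ inducing the base change isomorphisms on cohomology.
\end{lem}
\begin{proof}
Work in the analytic topology. Let $\mathcal A^\bullet$ be the complex of sheaves of smooth fibrewise $(0,\bullet)$-forms on $\mathcal Y$ with values in $\mathcal V$. In a local product chart, its sections are congruence classes of families parametrized by open subsets of $A$. These sheaves are fine, and there is a map $\mathcal V\to\mathcal A^\bullet$. We obtain a morphism $K^\bullet\to\pi_*\mathcal A^\bullet$ in the derived category of $\Of_M$-modules. Since $K^\bullet$ is bounded and locally free, and the sheaves $\mathcal Hom(K^i,\pi_*\mathcal A^k)$ are fine, this morphism is represented by a chain map. Restriction to a fibre commutes with $\mathcal V\to\mathcal A^\bullet$, so the chain map induces the base change isomorphisms.
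\end{proof}

The second fact will give $(R3)$. Let $\Omega^k$ be the middle term of the relevant Dolbeault complex, namely $\Omega^{0,2}(\fsl(\mathsf H))$ or $\Omega^{0,1}(N_S)$. The formulas \eqref{eq:q} define $q$ on all of $\Omega^k$. Pointwise linear algebra gives an antilinear isometric involution $*$ of $\Omega^k$ with
\[ q(\alpha,*\alpha')=c\,\langle\alpha,\alpha'\rangle_{L^2} \]
for a constant $c>0$. In case $(B)$ it is the tensor product of the real structures of $\Lambda^{0,2}$ and $\fsl=\fsu\otimes\C$. In case $(S)$ it comes from the determinant form on $2\times2$ matrices. Let $\alpha^\pm$ be the components of $\alpha$ in the eigenspaces $\Omega^k_\pm$ of $*$, so that $\re q(\alpha)=c(\|\alpha^+\|^2-\|\alpha^-\|^2)$.

\begin{lem}\label{lem:hodge}
The operator $\dbar^+:\Omega^{k-1}\to\Omega^k_+$ has the same kernel as $\dbar$. The map $\alpha\mapsto\alpha^+$ induces a surjection $\Ob_m\to\coker\dbar^+$ whose kernel is maximal negative.
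\end{lem}
\begin{proof}
By Stokes' theorem, $\ker\dbar$ is the $q$-orthogonal complement of $\im\dbar$. In particular $q(\dbar\xi)=0$, so $\|\dbar\xi\|^2=2\|\dbar^+\xi\|^2$. It also follows that $*$ exchanges $\ker\dbar$ and $\ker\dbar^*$. Hence $*$ preserves the harmonic space $\mathbb H$ and exchanges $\im\dbar$ and $\im\dbar^*$. The Hodge decomposition now gives $\Omega^k_+=\mathbb H_+\oplus\im\dbar^+$. The map in question is the projection $\mathbb H\to\mathbb H_+$, whose kernel is $\mathbb H_-=i\mathbb H_+$.
\end{proof}

The third fact, which will give $(R2)$, is classical deformation theory.

\begin{rmk}[Obstruction classes]\label{rmk:illusie}
The obstruction theory $\EE$ is defined by the Atiyah class of the universal sheaf $\mathcal G$, which exists locally on $M$. On $T_mM$ it induces the Kodaira--Spencer map, up to sign.

A nonzero $n\in\fn_m$ defines a subscheme $M_n\subset A$ with ideal $\ker(n:I\to\C_m)$. It is a square zero extension of $M$ by $\C_m$. Up to a universal sign, $\ob(n)\in\mathrm{Ext}^2(\mathcal G_m,\mathcal G_m)$ is the obstruction to extending $\mathcal G$ flatly over $M_n$ \cite[IV.3.1]{Illusie}, \cite{HT}. It has the usual \v Cech descriptions, again up to universal signs.
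\begin{enumerate}[$(1)$]
\item If $\mathcal G$ is locally free, it is the failure of lifted transition functions to satisfy the cocycle condition.
\item If $\mathcal Ext^2(\mathcal G_m,\mathcal G_m)=0$, its image in $H^1(\mathcal Ext^1(\mathcal G_m,\mathcal G_m))$ is the class of the torsor of isomorphism classes of local flat extensions.
\end{enumerate}
We need not determine these signs. Negating the chain map in $(R1)$ corrects the sign in $(R2)$, and the remaining sign on $T_mM$ is the $\epsilon$ allowed in the definition.
\end{rmk}

\subsection{$\mathrm{Spin}(7)$-instantons}

In case $(B)$, we have $\EE^\vee=R\pi_*\fsl(\mathcal G)[1]$. The Serre duality form is a constant multiple of \eqref{eq:q}, and we rescale it by Remark \ref{rmk:scale}.

Let $\cB$ be the Hilbert manifold of irreducible unitary connections of a high Sobolev class with the fixed determinant, modulo gauge transformations of determinant one. The bundle $\Lambda^2_7$ is the sum of $\R\omega$ and the real parts of the forms in $\Lambda^{0,2}_+$ \cite{DT,Lewis}. So the instanton equation is the vanishing of the Fredholm section
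\[ \fs(\nabla)=\big(K(\nabla),\ (F_\nabla^{0,2})^+\big), \]
where $K(\nabla)$ is the trace-free part of $i\Lambda_\omega F_\nabla$.

\begin{prop}\label{prop:instantons}
There is a smooth map $j:M\to\cB$ which is a bijection from $|M|$ onto $\fs^{-1}(0)$ and satisfies the hypotheses of Proposition \ref{prop:fredholm}.
\end{prop}
\begin{proof}
\emph{Points.} The number $q(F_\nabla^{0,2})$ is a Chern--Weil integral. It vanishes because $M$ is nonempty. So $(F^{0,2}_\nabla)^+=0$ implies $F^{0,2}_\nabla=0$, and the zeros of $\fs$ are the irreducible projectively Hermitian Yang--Mills connections. By the Donaldson--Uhlenbeck--Yau theorem \cite{UY} and the uniqueness of Hermite--Einstein metrics, they correspond bijectively to the points of $|M|$.

\emph{The linearization.} At a zero, $\Box=\dbar^*\dbar=\frac12\nabla^*\nabla$ is invertible on $\Omega^0(\fsl)$. It preserves the Hermitian and the skew-Hermitian sections. Hence
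\[ T\cB=\Omega^{0,1}(\fsl)/\dbar\Omega^0(\fsu)\cong\dbar\Omega^0(i\fsu)\oplus\ker\dbar^*. \]
By the K\"ahler identities, $dK(\alpha)$ is a nonzero constant times the Hermitian part of $\dbar^*\alpha$. So $d\fs$ is the direct sum of an isomorphism $\dbar\Omega^0(i\fsu)\to\Omega^0(i\fsu)$ and the restriction of $\dbar^+$ to $\ker\dbar^*$. The orthogonal projection to $\ker\dbar^*$ and the map $\alpha\mapsto(0,\alpha^+)$ form a chain map
\begin{equation}\label{eq:dolb}
[\Omega^{0,1}(\fsl)\to\Omega^{0,2}(\fsl)]\longrightarrow[T\cB\to\cF].
\end{equation}
It varies smoothly with the connection, because $\Box$ is invertible. By Lemma \ref{lem:hodge}, it identifies $H^1(\fsl)$ with $\ker d\fs$ and satisfies $(R3)$.

\emph{Local construction of $j$.} Fix $m$, represented by an instanton. Choose a neighbourhood $V$ of $m$ in $A$ and a finite Stein cover $\{X_i\}$ of $X$, with $\mathcal G$ trivial over each $(M\cap V)\times X_i$. After shrinking, we can lift its transition functions to holomorphic matrices $\theta_{ik}$ on $V\times(X_i\cap X_k)$ with the prescribed determinants. Let $u_i^0$ be the corresponding frames of $\mathsf H$ at $m$, and let $\{\chi_i\}$ be a partition of unity on $X$. For $V$ small, the formula $u_i=\sum_k\chi_ku_k^0\theta_{ki}$ defines smooth frames of $\mathsf H$ over $V\times X_i$, and
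\[ u_i\theta_{ik}\equiv u_k. \]
We rescale them to be compatible with the determinant.

The operators $D_i=u_i\circ\dbar\circ u_i^{-1}$ are integrable, and they are congruent on overlaps. Put $D=\sum\chi_iD_i$. Then $D\equiv D_i$ over $X_i$, so $D^2\equiv0$. Since $\Box$ is invertible, the implicit function theorem gives a smooth family $\xi$ of trace-free Hermitian endomorphisms over $V$, with $\xi(m)=0$, such that the Chern connection $\nabla$ of $e^\xi De^{-\xi}$ satisfies $K(\nabla)=0$. Then $\fs(\nabla)\equiv0$.

\emph{Gluing.} Let $\nabla,\nabla'$ be two families obtained in this way, and work near a common point $m$. Both describe the universal bundle over $M$, so $\nabla'\equiv\gamma\cdot\nabla$ for a smooth family $\gamma$ of complex gauge transformations of determinant one. By uniqueness of the Hermite--Einstein metric, $\gamma(m)$ is unitary. Write $\gamma=ue^\eta$ with $u$ unitary and $\eta$ Hermitian, so that $\eta(m)=0$. Then $K(e^\eta\cdot\nabla)\equiv0$. By Hadamard's lemma,
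\[ K(e^\eta\cdot\nabla)=K(e^\eta\cdot\nabla)-K(\nabla)=P\eta \]
for a smooth family $P$ of operators, where $P(m)$ is a nonzero multiple of $\Box$. Hence $\eta\equiv0$ and $\nabla'\equiv u\cdot\nabla$. The local families therefore define a smooth map $j:M\to\cB$ with $\fs j=0$.

\emph{Tangent and obstruction maps.} For $v\in T_mM$, the derivative of $D$ in the direction $v$ is a Dolbeault representative of the Kodaira--Spencer class, up to sign. Conjugating by $e^\xi$ changes it by an exact form. Together with the description of $\ker d\fs$, this gives $(C1)$. Composing Lemma \ref{lem:dolbeault} with \eqref{eq:dolb} gives $(R1)$.

Evaluate normal parts on a vector $n\in\fn_m$, and put
\[ e_{ik}=\nu(u_i\theta_{ik}u_k^{-1}-1),\qquad\alpha_i=\nu(D-D_i). \]
The \v Cech coboundary of $(e_{ik})$ is $u_i\,\nu(\theta_{ik}\theta_{kl}\theta_{il}^{-1}-1)\,u_i^{-1}$. By Remark \ref{rmk:illusie}, this cocycle represents $\pm\ob(n)$. Conjugation by $u_i\theta_{ik}u_k^{-1}$ takes $D_k$ to $D_i$, so $\alpha_i-\alpha_k=\dbar e_{ik}$. Finally $\nu(D^2)=\dbar\alpha_i$ on $X_i$, because $D_i^2=0$. These equations say that $\nu(D^2)$ is a Dolbeault representative of $\pm\ob(n)$. Since $\nu(\fs(\nabla))=(0,\nu(D^2)^+)$, we obtain $(R2)$.
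\end{proof}

\subsection{Cayley submanifolds}

In case $(S)$, taking ideal sheaves is an open embedding of $M$ in the moduli space of simple sheaves with trivial determinant \cite[Theorem 1.4]{BKP}. Let $\mathcal S\subset M\times X$ be the universal surface, with ideal sheaf $\mathcal I$ and normal bundle $\mathcal N$. We first describe $\EE$ in terms of $\mathcal N$; compare \cite[Proposition 1.9]{BKP}.

\begin{lem}\label{lem:normal}
There is an isomorphism $\EE^\vee\cong R\pi_*\mathcal N$ with the following properties.
\begin{enumerate}[$(1)$]
\item The Serre duality form on $H^1(N_S)$ is a fixed nonzero multiple of \eqref{eq:q}.
\item Up to universal signs, the map $T_mM\to H^0(N_S)$ is the usual one, and $\ob(n)\in H^1(N_S)$ is the class of the torsor of local flat extensions of $\mathcal S$ over $M_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Locally $\mathcal I$ has a two-term Koszul resolution. It shows that $\mathcal Hom(\mathcal I,\mathcal I)=\Of$, that $\mathcal Ext^{\geq2}(\mathcal I,\mathcal I)=0$, and that the connecting map
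\[ \mathcal N=\mathcal Hom(\mathcal I,\Of_{\mathcal S})\longrightarrow\mathcal Ext^1(\mathcal I,\mathcal I) \]
is an isomorphism. So $R\mathcal Hom(\mathcal I,\mathcal I)_0[1]\cong\mathcal N$, and we push forward. Up to sign, the connecting map takes the difference of two local extensions of a subscheme to the difference of their ideal sheaves. Thus $(2)$ follows from Remark \ref{rmk:illusie}.

The trace pairing gives an isomorphism $N_S\to\mathcal Ext^2(N_S,\Of_X)=N_S^*\otimes\det N_S$. It is natural for local biholomorphisms of the pair $(X,S)$, and all such pairs are locally isomorphic to $(\C^2\times\C^2,\C^2\times0)$. Invariance under $\mathrm{GL}_2$ acting on the second factor shows that it is a universal multiple of the wedge product. Duality for the embedding $S\subset X$, with the isomorphism $\det N_S\cong K_S$ given by $\Omega$, now gives $(1)$.
\end{proof}

The Cayley planes form a subbundle of codimension $4$ in the bundle of oriented $4$-planes of $X$. They are the planes on which $\Phi$ attains its maximum value $1$ \cite{HL}. On a tubular neighbourhood of this subbundle, choose a rank $4$ bundle $\mathsf Q$ and a section $\mathsf t$ that cuts it out transversally. The equation $\fs(S)=\gamma_S^*\mathsf t=0$ is elliptic \cite{McLean}, so it is a Fredholm problem of the second kind.

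\begin{prop}\label{prop:cayley}
The universal surface defines a smooth map $j:M\to\cB$ which satisfies the hypotheses of Proposition \ref{prop:fredholm}.
\end{prop}
\begin{proof}
\emph{The linearization.} Write the planes near a complex plane $T_yS$ as graphs of maps $\alpha'+\alpha:T_yS\to N_{S,y}$, with $\alpha'$ linear and $\alpha$ antilinear. By Wirtinger's inequality and unitary invariance, the value of $\frac12\omega^2$ on such a plane is $1-c|\alpha|^2$ to second order, with $c\geq0$. By the definition of $q$, the value of $\Phi$ is therefore
\[ 1-c|\alpha|^2-c'\big(|\alpha^+|^2-|\alpha^-|^2\big) \]
to second order, with $c'>0$. The null space of this Hessian lies in $\{\alpha^+=0\}$, and it contains the tangent space to the Cayley planes. Both of these have codimension $4$, so they are equal. Along the complex planes we may thus identify $\mathsf Q$ with $(\Lambda^{0,1}\otimes N_S)_+$, so that $d\mathsf t(\alpha'+\alpha)=\alpha^+$.

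A normal field $v$ moves the tangent planes of $S$ by its normal covariant derivative, whose antilinear part is $\dbar v$. Hence $d\fs=\dbar^+$ at a complex surface; compare \cite{Moore}. By Lemma \ref{lem:hodge}, the chain map
\[ (\id,\ \alpha\mapsto\alpha^+):[\Omega^0(N_S)\to\Omega^{0,1}(N_S)]\longrightarrow[T\cB\to\cF] \]
identifies $H^0(N_S)$ with $\ker d\fs$ and satisfies $(R3)$.

\emph{The map $j$.} Fix $m$, corresponding to $S$, and a smooth tubular neighbourhood of $S$. Cover $S$ by finitely many small open sets $X_i\subset X$. For a neighbourhood $V$ of $m$ in $A$, choose holomorphic maps $h_i:V\times X_i\to\C^2$ which cut out $\mathcal S$ over $M\cap V$. After shrinking, the zero set of $h_i(x,\cdot)$ is the graph of a local section $v_i(x)$ of $N_S$. It is a piece of complex surface, so $\fs(v_i)=0$.

Modulo $I$, the maps $h_i$ and $h_k$ generate the same ideal. So $h_k(x,v_i(x))\equiv0$. Since $h_k$ is a coordinate on the fibres of the tubular neighbourhood, this gives $v_i\equiv v_k$. Let $v=\sum\chi_iv_i$ for a partition of unity on $S$. Then $v\equiv v_i$ wherever $v_i$ is defined, so $\fs(v)\equiv0$.

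The congruence class of $v$ is characterized by one condition: the local equations of $\mathcal S$ are congruent to zero on the total space of the family. This condition does not mention the tubular neighbourhood or the other choices. So the local families glue to a smooth map $j:M\to\cB$ with $\fs j=0$. It is injective on points, and its derivative is the usual isomorphism $T_mM\to H^0(N_S)$. This gives $(C1)$, and Lemmas \ref{lem:dolbeault} and \ref{lem:normal} give $(R1)$.

\emph{The obstruction map.} Evaluate normal parts on $n\in\fn_m$. The equations $h_i=0$ define local flat extensions of $\mathcal S$ over $M_n$, and their differences are the holomorphic normal fields $\nu(v_i-v_k)$. By Lemma \ref{lem:normal}, this cocycle represents $\pm\ob(n)$. Hence the forms $\dbar\nu(v-v_i)$ glue to a Dolbeault representative of $\pm\ob(n)$. By \eqref{eq:chain},
\[ \nu(\fs(v))=\nu(\fs(v)-\fs(v_i))=\dbar^+\nu(v-v_i), \]
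which is $(R2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:fredholm}, \ref{prop:instantons} and \ref{prop:cayley}, the space $|M|$ is an open subset of $\cM$, and its Kuranishi model is a real form of $\EE$. In case $(B)$ it is all of $\cM$.

In case $(S)$, a Cayley submanifold homologous to a member of $M$ has $\int\Omega=0$. Its volume is then $\int\frac12\omega^2$, so it is complex by Wirtinger's inequality. Thus the part of $\cM$ with this homology class, which is open and closed, is a disjoint union of open sets of the form $|M|$, one for each Chern character. So $|M|$ is also closed.

Assertions $(1)$ and $(2)$ now follow from Theorem \ref{thm:unique} and Proposition \ref{prop:BJ}, with Remark \ref{rmk:scale} accounting for the normalization of $q$.
\end{proof}

\subsection{Reduced cycles}

We recall the construction of \cite[Theorem 1.6]{BKP}; for bundles, see the fixed determinant version of \cite[Theorem 1.15]{BKP}. Let $P_\C\subset H^1(X,T_X)$ be a maximal nondegenerate subspace for $q\circ o_m$. Contraction with the Atiyah class induces the maps \eqref{eq:o}, up to a constant, and gives an orthogonal decomposition
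\[ \EE^\vee=(\EE^{\red})^\vee\oplus(P_\C\otimes\Of_M)[-1]. \]
Accordingly we can take $E=E^{\red}\oplus(P_\C\otimes\Of_M)$, with $a$ taking values in $E^{\red}$. The projection to $P_\C$ is a cosection, so the support of $C$ lies in $E^{\red}$ by the cone reduction lemma of Kiem and Li \cite{KL}. The reduced cycle is
\[ [M]^{\red}=\sqrt e(E^{\red},\tau)\cap[C], \]
and it is independent of $P_\C$.

In particular, $(P1)$--$(P3)$ hold for $E^{\red}$ and the $E^{\red}$-component of $\bar s$, so the results of Section 3 apply to $\EE^{\red}$. Its obstruction space is $\Ob_m^{\red}=o_m(P_\C)^\perp$, and its obstruction map agrees with $\ob$ on $\fc_m$.

\begin{proof}[Proof of Theorem \ref{thm:reduced}]
Let $P\subset H^1(X,T_X)$ be the image of $T_0\Delta$. The form $q\circ o_m$ is real and positive definite on $P$, and $\dim_\R P=\ell$. So we may take $P_\C=P\oplus iP$. The equations for the structures $\Phi_b$ form a Fredholm problem $\fs_\Delta$ on $\cB\times\Delta$. We check the hypotheses of Proposition \ref{prop:fredholm} for $\EE^{\red}$ and the map $(j,0)$.

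Consider a path $b(t)$ in $\Delta$ through the origin. To first order, the vectors of type $(0,1)$ for $J_{b(t)}$ are $\bar\zeta+t\mu(\bar\zeta)$, where $\mu$ represents the Kodaira--Spencer class. In case $(B)$, fix an instanton for $b=0$. The derivative of its $(0,2)$-curvature along the path is $\mu\lrcorner F$. The derivative of $K$ does not affect the cokernel, because the first summand of $\cF$ lies in $\im d\fs$. In case $(S)$, the vectors $\bar\zeta+t\mu(\bar\zeta)$ with $\bar\zeta\in T^{0,1}_yS$ determine a path of $J_{b(t)}$-complex planes, on which $\mathsf t_{b(t)}$ vanishes. So the derivative of $\fs_\Delta$ at fixed $S$ is $-(\mu|_S\bmod TS)^+$. In both cases the derivative has class $\pm\rho_m(o_m(\mu))$ in $\coker d\fs$.

Put $H_-=\ker\rho_m$. Since $o_m(P)$ is positive, it meets $H_-$ in zero. Therefore
\[ \ker d\fs_\Delta=\ker d\fs,\qquad \coker d\fs_\Delta=\Ob_m/(H_-\oplus o_m(P)). \]
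This gives $(C1)$. Conditions $(R1)$ and $(R2)$ follow from those for $\fs$, by restricting the chain map to $[T\to E^{\red}]$.

To prove $(R3)$, suppose that $0\neq v\in\Ob^{\red}_m$ maps to zero in the cokernel. Write $v=v_-+p$ with $v_-\in H_-$ and $p\in o_m(P)$. As $v$ is orthogonal to $o_m(P)$, we have $v_-\neq0$ and
\[ \re q(v)=\re q(v_-)-q(p)<0. \]
So the kernel of $\Ob_m^{\red}\to\coker d\fs_\Delta$ is negative. With $h=\dim_\C\Ob_m$, it has real dimension at most $h-\ell$. The source has real dimension $2(h-\ell)$ and the target has real dimension $h-\ell$. Hence the map is onto and its kernel is maximal negative.

By Proposition \ref{prop:fredholm}, the subset $|M|\times\{0\}$ is open in $\cM_\Delta$, and its Kuranishi model is a real form of $\EE^{\red}$. The subset is closed because it is closed in the central fibre. Theorem \ref{thm:unique} completes the proof.
\end{proof}

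\appendix
\section{Square root Euler classes and Thom classes}

The following comparison underlies \cite[Theorem 4]{OT2}. We give a short proof which shows that no compactness is needed.

\begin{prop}\label{prop:sqrt}
Let $E$ be an oriented quadratic bundle of even rank on a quasi-projective scheme $Y$, and let $\tau$ be an isotropic section with zero scheme $Z$. For every cycle $\zeta$ on $Y$,
\[ \cl\big(\sqrt e(E,\tau)\cap\zeta\big)=(\tau^+)^*\Th(E_+)\cap\cl(\zeta)\quad\text{in }H^{\BM}_*\big(|Z|;\Z[\tfrac12]\big). \]
\end{prop}
\begin{proof}
Suppose first that $\tau=0$. The Edidin--Graham class $\sqrt e(E)$ is obtained from the top Chern class of a positive maximal isotropic subbundle on the isotropic flag bundle \cite{EG}, \cite[Section 3]{OT1}. Projection identifies this subbundle with the pullback of $E_+$, as an oriented real bundle. By the projection formula, $\sqrt e(E)$ acts on homology as the Euler class $e(E_+)$.

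In general we use the description of $\sqrt e(E,\tau)$ by blowing up, due to Kiem and Park \cite{KP}. Both sides commute with proper pushforward. So we may assume that $Y$ is integral, that $\zeta=[Y]$, and that $Z$ is a Cartier divisor. Then $\tau$ is the canonical section of an isotropic line subbundle $L=\Of(Z)\subset E$, and their formula reads
\[ \sqrt e(E,\tau)\cap[Y]=\sqrt e(L^\perp/L)\cap[Z]. \]
Projection embeds $L$ in $E_+$ and gives an oriented splitting $E_+\cong L\oplus(L^\perp/L)_+$. In this splitting $\tau^+=(\tau,0)$. The right hand side of the proposition is therefore $e((L^\perp/L)_+)\cap\cl[Z]$. We conclude by the first case, applied to $L^\perp/L$.
\end{proof}

\begin{thebibliography}{PTVV13}

\bibitem[BF97]{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. \textbf{128} (1997), 45--88.

\bibitem[BJ17]{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. \textbf{21} (2017), 3231--3311.

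\bibitem[BKP22]{BKP} Y.~Bae, M.~Kool and H.~Park, \emph{Counting surfaces on Calabi--Yau 4-folds I: foundations}, arXiv:2208.09474.

\bibitem[BL00]{BL} J.~Bryan and N.~C.~Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000), 371--410.

\bibitem[CL14]{CL1} Y.~Cao and N.~C.~Leung, \emph{Donaldson--Thomas theory for Calabi--Yau 4-folds}, arXiv:1407.7659.

\bibitem[CL15]{CL2} Y.~Cao and N.~C.~Leung, \emph{Relative Donaldson--Thomas theory for Calabi--Yau 4-folds}, arXiv:1502.04417.

\bibitem[DT98]{DT} S.~K.~Donaldson and R.~P.~Thomas, \emph{Gauge theory in higher dimensions}, in: The Geometric Universe (Oxford, 1996), Oxford Univ. Press, 1998, 31--47.

\bibitem[EG95]{EG} D.~Edidin and W.~Graham, \emph{Characteristic classes and quadric bundles}, Duke Math. J. \textbf{78} (1995), 277--299.

\bibitem[Ful98]{Fulton} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

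\bibitem[HL82]{HL} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem[HT10]{HT} D.~Huybrechts and R.~P.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. \textbf{346} (2010), 545--569.

\bibitem[Ill71]{Illusie} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[Joy12]{Joyce} D.~Joyce, \emph{An introduction to d-manifolds and derived differential geometry}, arXiv:1206.4207.

\bibitem[Kar26]{Karpov} I.~Karpov, \emph{GW/PT-correspondence for CY 4-fold II: virtual classes}, arXiv:2611.03566.

\bibitem[KL13]{KL} Y.-H.~Kiem and J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013), 1025--1050.

\bibitem[KP20]{KP} Y.-H.~Kiem and H.~Park, \emph{Localizing virtual cycles for Donaldson--Thomas invariants of Calabi--Yau 4-folds}, arXiv:2012.13167.

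\bibitem[KT14]{KT} M.~Kool and R.~P.~Thomas, \emph{Reduced classes and curve counting on surfaces I: theory}, Algebr. Geom. \textbf{1} (2014), 334--383.

\bibitem[Lew98]{Lewis} C.~Lewis, \emph{$\mathrm{Spin}(7)$ instantons}, D.Phil. thesis, University of Oxford, 1998.

\bibitem[McL98]{McLean} R.~C.~McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem[Moo17]{Moore} K.~Moore, \emph{Cayley deformations of compact complex surfaces}, arXiv:1710.08799.

\bibitem[OT23a]{OT1} J.~Oh and R.~P.~Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023), 1333--1409.

\bibitem[OT23b]{OT2} J.~Oh and R.~P.~Thomas, \emph{Complex Kuranishi structures and counting sheaves on Calabi--Yau 4-folds, II}, arXiv:2305.16441.

\bibitem[Par24]{Pardon} J.~Pardon, \emph{Representability in non-linear elliptic Fredholm analysis}, arXiv:2401.00184.

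\bibitem[PTVV13]{PTVV} T.~Pantev, B.~To\"en, M.~Vaqui\'e and G.~Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES \textbf{117} (2013), 271--328.

\bibitem[Sie99]{Siebert} B.~Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier \textbf{49} (1999), 1743--1795.

\bibitem[Ste24]{Steffens} P.~Steffens, \emph{Representability of elliptic moduli problems in derived $C^\infty$-geometry}, arXiv preprint, April 2024.

\bibitem[STV15]{STV} T.~Sch\"urg, B.~To\"en and G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. \textbf{702} (2015), 1--40.

\bibitem[UY86]{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

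\end{thebibliography}
\end{document}
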